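\documentclass[10pt,a4paper,leqno]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{theorem}[prop]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[prop]{Definition}
\newtheorem{remark}[prop]{Remark}
\newcommand{\BC}{\mathbb C}
\newcommand{\BP}{\mathbb P}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\BR}{\mathbb R}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\OO}{\mathcal O}
\newcommand{\HH}{\mathcal H}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Quot}{Quot}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\reg}{reg}

\title[Cohomological DT invariants and the entropy enigma]{Cohomological Donaldson--Thomas invariants of compact Calabi--Yau threefolds, and the entropy enigma}
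\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that on every projective Calabi--Yau threefold the cohomological Donaldson--Thomas invariant of two-dimensional sheaves of charge $\Lambda\gamma$, with ample support class, has dimension at least $\exp(c\Lambda^3)$ for large divisible $\Lambda$. This exceeds the growth $\exp(c\Lambda^2)$ given by the area of a single black hole, and establishes the \emph{entropy enigma} of Denef--Moore for the unsigned count of BPS states. We also obtain a lower bound $\exp(cd^{3/2})$ in rank one and degree $d$, and the Maldacena--Strominger--Witten entropy as a lower bound in the Cardy limit.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The aim of this paper is to bound from below the growth of refined Donaldson--Thomas invariants of a compact Calabi--Yau threefold. Throughout, $X$ is a smooth connected complex projective threefold with $\omega_X\cong\OO_X$ and $H^1(\OO_X)=0$. For a moduli scheme $M$ of stable sheaves on $X$ we study
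\[
\HH(M)=H^*(M,\Phi_M),
\]
where $\Phi_M$ is the perverse sheaf of vanishing cycles (cf.~\S\,\ref{sec:coDT}). For projective $M$, the Euler characteristic of $\HH(M)$ is the numerical DT invariant. Its dimension is the mathematical model for the number of BPS states.

For points on $\mathbb A^3$ the asymptotics are well understood. By Behrend--Bryan--Szendr\H{o}i \cite{BBS} and Cazzaniga--Ralaivaosaona--Ricolfi \cite{CRR}, the refined invariant of $\Quot_{\mathbb A^3}(\OO^{\oplus r},n)$ is a weighted count of $r$-colored plane partitions, and the weights are asymptotically Gaussian \cite{Morrison,CRR}. The logarithm of the number of states is $O(r^{1/3}n^{2/3})$, so it grows at most linearly when the charge $(r,n)$ is rescaled.

On a compact threefold the expected growth comes from black holes. A single black hole of charge $\Lambda\gamma$ has entropy proportional to $\Lambda^2$. Denef and Moore \cite{DM,DMpin} discovered that, for the charge of a two-dimensional sheaf, supergravity also has two-centered solutions with entropy proportional to $\Lambda^3$. They called this the \emph{entropy enigma}, and pointed out that a microscopic count in this regime was missing.

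Let $M(\gamma)$ be the moduli scheme of Gieseker stable sheaves with Chern character $\gamma=(0,P,Q,s)\in H^{\mathrm{ev}}(X,\BQ)$, where $P$ is ample and is used as the polarisation. Our main result finds the predicted states on every $X$.

\begin{thm}\label{thm:enigma}
For every such $\gamma$ there is $c>0$ such that
\[
\dim\HH\bigl(M(\Lambda\gamma)\bigr)\geq\exp(c\Lambda^3)
\]
for all sufficiently large and divisible integers $\Lambda$. Moreover, $M(\Lambda\gamma)$ has at least $\exp(c\Lambda^3)$ generically smooth irreducible components.
\end{thm}

Theorem \ref{thm:window} gives the same bound on a whole window of charges. The sheaves we use are the ideals $I_{C/D}$ of curves in divisors, in agreement with the D6--anti-D6 picture of \cite{DM}. Feyzbakhsh and Thomas \cite{FT} describe the moduli of such sheaves when the degree of $D$ is very large compared with the invariants of $C$. Wall-crossing formulas near the Bogomolov--Gieseker bound appear in \cite{Toda,Fey}. The charges $\Lambda\gamma$ lie outside these ranges: our curves impose conditions on nearly half of the sections of $\OO_X(D)$.

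The source of the entropy is a statement in rank one. Let $I_\chi(\beta)$ be the Hilbert scheme of curves of class $\beta\in H^4(X,\BQ)$ and Euler characteristic $\chi$, and let $P_\chi(\beta)$ be the corresponding space of stable pairs \cite{PT}. From now on, $H$ is any sufficiently large multiple of a fixed ample divisor.

\begin{thm}\label{thm:rankone}
There is $c>0$ with the following property. For every $\varepsilon>0$, all large $m$, and all integers $n$ with $\varepsilon m^{3/2}\leq n\leq cm^{3/2}$,
\[
\dim\HH\bigl(I_{-n}(mH^2)\bigr)\geq e^{n},\qquad \dim\HH\bigl(P_{-n}(mH^2)\bigr)\geq e^{n}.
\]
\end{thm}

Under the scaling $(m,n)\mapsto(\lambda^2m,\lambda^3n)$ this is the growth $\exp(c\lambda^3)$ suggested by black hole entropy in \cite{DM}. Our last result concerns the Cardy limit, in which the divisor class is fixed.

\begin{thm}\label{thm:cardy}
Fix $\beta\in H^4(X,\BZ)$ and set $c_L=H^3+c_2(X)\cdot H$. There is $c>0$ such that, for all large integers $n$,
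\[
\dim\HH\Bigl(M\bigl(0,H,\beta-\tfrac12H^2,\tfrac16H^3-n\bigr)\Bigr)\geq c\,n^{-\frac{b_2(X)+5}{4}}\exp\Bigl(2\pi\sqrt{c_Ln/6}\Bigr).
\]
\end{thm}

The exponent is the entropy of Maldacena--Strominger--Witten \cite{MSW}. The power of $n$ is that of a modular form of the expected weight $-1-b_2(X)/2$. This is the easiest of the three results. It makes rigorous, by means of a theorem of Voisin \cite{Voisin}, the count of divisors made rigid by a flux in \cite{Gaiotto} and \cite[App.~G]{DM}; see also \cite{FT}.

All three theorems are lower bounds on dimensions, valid for every orientation. We prove no upper bounds. We also do not exclude cancellations in the Euler characteristic or in the virtual motive, so the question of \cite{DM} about the signed invariants is not settled here. For numerical work on it see \cite{HKMT,AKP}.

The moduli spaces above may be very singular, and a smooth open subset need not contribute to $\HH(M)$. We show that it does contribute if it is an iterated fibration in curves of genus at least two (Lemma \ref{lem:survive}). We then construct $\exp(ck^3)$ families of this kind in the Hilbert scheme of curves of degree about $k^2$, with sharp control on the regularity of the curves (Proposition \ref{prop:main}). The theorems are proved in \S\,\ref{sec:asymptotics}, and the construction occupies \S\,\ref{sec:construction}.

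\section{Background material}

We set $\kappa=H^3$, $h=h^0(\OO_X(H))$ and $\nu=h-2$. We take $H$ very ample, with $\nu\geq11$, and large enough for Proposition \ref{prop:voisin} to hold. Twists are by $H$. Note that $H^1(\OO_X(D))=H^2(\OO_X(D))=0$ when $D$ is ample, antiample or zero.

\subsection{Cohomological DT invariants}\label{sec:coDT}

A moduli scheme $M$ of stable sheaves or stable pairs on $X$ is a d-critical locus, and it admits an orientation \cite{JU}. Each orientation gives a perverse sheaf $\Phi_M$ \cite[Thm.~6.9]{BBDJS}, which we take with complex coefficients. The only property we need is the following.
\begin{equation}\label{eq:local}
\parbox{0.85\textwidth}{On a smooth connected open subscheme $U\subset M$ one has $\Phi_M|_U=\mathcal L[\dim U]$, where $\mathcal L$ is a rank one local system with monodromy in $\{\pm1\}$.}
\end{equation}
We find such subschemes by a standard criterion. An injective morphism from a smooth variety of dimension $d$ is an open immersion if the tangent spaces of the target have dimension at most $d$ along the image.

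\subsection{Towers of curves}

\begin{definition}
A field extension $K/K_0$ is a \emph{tower} if there is a chain $K_0\subset K_1\subset\dots\subset K_r=K$ in which each $K_{i+1}$ is either finite over $K_i$, or the function field of a smooth projective geometrically connected $K_i$-curve of genus at least $2$. An irreducible complex variety is a tower if its function field is a tower over $\BC$.
\end{definition}

\begin{lemma}\label{lem:survive}
Suppose that $M$ contains $N$ disjoint open subschemes, each of which is a projective bundle, possibly of relative dimension zero, over a smooth tower. Then $\dim\HH(M)\geq N$.
\end{lemma}

\begin{proof}
For $U\subset M$ open, the map $H^*_c(U,\Phi_M)\to H^*(U,\Phi_M)$ factors through $\HH(M)$. A local system on a projective bundle comes from the base. By \eqref{eq:local} and the projective bundle formula, it is enough to show that
\[
H^d_c(Y,\mathcal L)\to H^d(Y,\mathcal L)
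\]
is nonzero, for a smooth tower $Y$ of dimension $d$ and any $\mathcal L$ with monodromy in $\{\pm1\}$.

Let $\widetilde Y\to Y$ be the double cover, possibly split, defined by $\mathcal L$. Let $Z$ be a smooth projective equivariant compactification of $\widetilde Y$. By Hodge theory, a nonzero class in $H^{d,0}(Z)$ restricts to zero on $Z\setminus\widetilde Y$ and to a nonzero class on $\widetilde Y$. So it suffices to find a nonzero anti-invariant regular $d$-form on $Z$.

We prove that such a form exists for towers over any finitely generated extension $K_0$ of $\BC$, by induction on $d$. The case $d=0$ is clear. For $d>0$ we absorb the initial finite steps into $K_0$, so that $K_1=K_0(\Gamma)$ for a curve $\Gamma$ of genus $g\geq2$. After an equivariant blowup we have an invariant morphism $f\colon Z\to\Gamma$. Let $\mathcal E$ be the anti-invariant summand of $f_*\omega_{Z/\Gamma}$. It has positive rank by induction. It has nonnegative degree by the semipositivity theorem of Fujita \cite{Fujita}; see \cite[Thm.~III]{Viehweg} for arbitrary surjective morphisms. Riemann--Roch gives $h^0(\mathcal E\otimes\omega_\Gamma)\geq(g-1)\operatorname{rk}\mathcal E>0$.
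\end{proof}

\begin{remark}
The proof uses nothing about $M$ outside the given open sets. So when strictly semistable sheaves exist, our bounds also hold for any constructible complex on the semistable moduli space that extends $\Phi_M$.
\end{remark}

\subsection{Rigid surfaces}\label{sec:rigid}

For a smooth $T\in|H|$ and $\lambda\in H^{1,1}(T)$, let $\mu_\lambda\colon H^0(\OO_T(1))\to H^2(\OO_T)$ be contraction with the Kodaira--Spencer class. It is the first order obstruction to $\lambda$ remaining of type $(1,1)$. Since $\omega_T=\OO_T(1)$, its source and target have the same dimension.

\begin{prop}[{\cite[Prop.~2]{Voisin}}]\label{prop:voisin}
If $H$ is a sufficiently large multiple of an ample divisor, then for general $T\in|H|$ there is a $\lambda$ such that $\mu_\lambda$ is bijective.
\end{prop}

Let $V=\ker(H^2(T,\BR)\to H^4(X,\BR))$ and $v=\dim V$. We identify the spaces $V$ of nearby surfaces. Classes coming from $X$ have $\mu=0$, so we may take $\lambda\in V$. As in \cite[\S\,1]{Voisin}, the projection to $V$ from the bundle of real vanishing $(1,1)$-classes is then a local diffeomorphism at $\lambda$. Inverting it gives an open cone $\Omega\subset V$ and a scale invariant $C^\infty$ submersion
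\[
\tau\colon\Omega\to|H|,
\]
such that each $\lambda\in\Omega$ has type $(1,1)$ on the smooth surface $\tau(\lambda)$, with $\mu_\lambda$ bijective.

We call $(T,L)$ a \emph{rigid pair} if $T=\tau(\lambda)$ and $L$ is a line bundle on $T$ whose first Chern class has orthogonal projection $\lambda$ to $V$. In this case $L$ extends to no nontrivial first order deformation of $T$ in $X$.

\subsection{Complete intersections and general position}\label{sec:ci}

Let $D_1,D_2$ be very ample, with $D_2-D_1$ ample or zero. A \emph{curve of type $(D_1,D_2)$} is a smooth complete intersection $A$ of members of $|D_1|$ and $|D_2|$. It is connected, of genus at least $2$, and $N_A=\OO_A(D_1)\oplus\OO_A(D_2)$. By the Koszul complex, $H^0(\OO_X(D_i))\to H^0(\OO_A(D_i))$ is onto. Hence these curves form a smooth irreducible open subscheme of $\Hilb X$. We write $d_i=h^0(\OO_A(D_i))$. Two cases will be used repeatedly:
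\begin{align*}
(bH,bH)&:\quad d_1=d_2=N_b:=h^0(\OO_X(b))-2\sim\kappa b^3/6,\\
(H,aH),\ a\geq2&:\quad d_1=h-1,\quad d_2=:f_a=\kappa a^2/2+O(a).
\end{align*}
A \emph{linear section} is a curve of type $(H,H)$. Linear sections have degree $\kappa$ and $\chi(\OO)=-\kappa$, and they form an open subset of $\Gr=\Gr(2,h)$. Through $\nu$ general points of $X$ there is exactly one, and it is general.

For a curve $C\subset X\subset\BP^{h-1}$, let $\reg C$ be the Castelnuovo--Mumford regularity of its ideal in $\BP^{h-1}$. If $k\geq\reg C$, then $C$ is cut out by forms of degree $k$, and $H^1(X,I_C(k))=H^2(X,I_C(k))=0$. Conversely, if these groups vanish for all $k\geq\rho$, where $\rho\geq1$, then $\reg C\leq\rho+O(1)$. In particular, a curve of type $(bD_1,bD_2)$ has regularity $O(b)$. For curves with no common component one has \cite{Caviglia}
\begin{equation}\label{eq:subadd}
\reg(C\cup C')\leq\reg C+\reg C'.
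\end{equation}

\begin{lemma}\label{lem:sections}
Let $\Sigma_1,\dots,\Sigma_t$ be general linear sections.
\begin{enumerate}
\item Their union has regularity at most $\sqrt{6t}+O(1)$.
\item An effective divisor $D$ with $H^2\cdot D=\kappa y$ contains fewer than $(y+1)^2$ of them.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By the theorem of Hartshorne--Hirschowitz \cite{HHlines}, $t$ general lines in $\BP^3$ impose independent conditions on forms of degree $k$ whenever $t(k+1)\leq\binom{k+3}{3}$. So their ideal $I$ has regularity at most $\sqrt{6t}+O(1)$. Their preimages under a finite linear projection $\pi\colon X\to\BP^3$ are disjoint linear sections. The ideal of their union has direct image $I\otimes\pi_*\OO_X$, and $\pi_*\OO_X$ is a fixed vector bundle. The claim follows by semicontinuity.

(2) We show that a divisor containing $q^2$ general linear sections has degree at least $q\kappa$. Chow varieties are proper, so it is enough to check one collection. Take the intersection of two unions of $q$ general hyperplane sections. It has degree $q^2\kappa$ and is cut out by two forms of degree $q$. If $D$ contains it, a general combination of the two forms meets $D$ properly, and B\'ezout's theorem gives $q^2\kappa\leq q\,H^2\cdot D$.
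\end{proof}

We also use two classical facts.
\begin{itemize}
\item[$\circ$] \emph{Rado's theorem} \cite{Rado}. Given finitely many subsets of a vector space, any $i$ of which span a space of dimension at least $i$, one can choose linearly independent vectors, one from each subset.
\item[$\circ$] \emph{The trisecant lemma} \cite[Prop.~2.6]{CC}. The span of $s\leq r-2$ general points of an irreducible nondegenerate surface in $\BP^r$ contains no other point of the surface.
\end{itemize}

\section{The entropy enigma and asymptotics}\label{sec:asymptotics}

In \S\,\ref{sec:families} we state the existence result for curves. Theorems \ref{thm:rankone} and \ref{thm:enigma} are deduced from it in \S\,\ref{sec:rankone} and \S\,\ref{sec:enigma}. The proof of Theorem \ref{thm:cardy}, in \S\,\ref{sec:cardy}, is independent of it.

\subsection{Many families of curves}\label{sec:families}

Fix a very ample divisor $E$ with $E-H$ ample. It serves only to reach curve classes that are not proportional to $H^2$.

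\begin{prop}\label{prop:main}
Fix $0<\eta\leq1/2$ and $\delta>0$ with $\kappa\delta^2\leq\eta/11$. Let $k$ be large, let $0\leq\ell\leq k$ be an integer, and set $a=\lfloor\delta k\rfloor$. There are integers
\[
0\leq m_*=o(k^2),\qquad\chi_*=o(k^3),\qquad\theta=\kappa a^2+O(k)
\]
with the following property. For any integers $\eta k^2\leq t\leq k^2$, $0\leq u\leq k$ and $0\leq j\leq k^2\log k$, set
\begin{equation}\label{eq:charges}
\beta=(t+ua+m_*)H^2+\ell EH,\qquad\chi=\chi_*-(\kappa+\nu)t-\theta u-j.
\end{equation}
Then $I_\chi(\beta)$ contains at least $\exp\bigl(\tfrac32\kappa ua^2-O(k^2)\bigr)$ disjoint open subschemes that are smooth towers. Every curve in them is a reduced union
\[
C=\Sigma_1\cup\dots\cup\Sigma_t\cup C^\flat,
\]
where the $\Sigma_l$ are linear sections satisfying the conclusions of Lemma \ref{lem:sections}, and $\reg C^\flat\leq2u+3a+o(k)$. All error terms are uniform in $\ell,t,u,j$.
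\end{prop}

\subsection{Deducing Theorem \ref{thm:rankone}}\label{sec:rankone}

Take $\eta=1/2$, $\kappa\delta^2=1/22$, $c=\kappa\delta^2/2$, $\ell=0$ and $k=\lceil\sqrt m\,\rceil$. For $0\leq u\leq k$ set $t=m-ua-m_*$, which lies in $[k^2/2,k^2]$ for large $m$. Let $g(u)$ be the value of $-\chi$ in \eqref{eq:charges} at $j=0$. Then $g(u)=\kappa ua^2+o(k^3)$, so $g(0)<n<g(k)$. Consecutive values of $g$ differ by $O(k^2)$. Hence there is a $u$ for which $j=n-g(u)$ is in the allowed range.

For this $u$ we have $\kappa ua^2=n-o(k^3)$, so Proposition \ref{prop:main} gives at least $e^n$ open towers in $I_{-n}(mH^2)$. They consist of Cohen--Macaulay curves, so they are also open in $P_{-n}(mH^2)$. We conclude by Lemma \ref{lem:survive}.\qed

\subsection{Deducing Theorem \ref{thm:enigma}}\label{sec:enigma}

Let $C$ be a curve in $I_\chi(\beta)$ lying on a divisor $D\in|kH|$. The sheaf $I_{C/D}=I_C/\OO_X(-k)$ has Chern character
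\[
\gamma(k,\beta,\chi)=\bigl(0,\;kH,\;-\tfrac12k^2H^2-\beta,\;\tfrac16\kappa k^3-\chi\bigr).
\]
For a class $\gamma=(0,kH,Q,s)$ we define the reduced point charge
\[
\hat n(\gamma)=\frac{(H\cdot Q)^2}{2\kappa k}-s.
\]
It is unchanged under twisting by $\OO_X(1)$, and $\hat n(\Lambda\gamma)=\Lambda\hat n(\gamma)$. Writing $H\cdot\beta=\kappa m$, we find
\begin{equation}\label{eq:nhat}
\hat n\bigl(\gamma(k,\beta,\chi)\bigr)=\kappa k^3\varphi(m/k^2)+\chi,\qquad\varphi(x)=-\frac1{24}+\frac{x+x^2}{2}.
\end{equation}
The function $\varphi$ maps $(0,\frac16)$ increasingly onto $(-\frac1{24},\frac1{18})$. Its value at $0$ corresponds to $\OO_D$.

\begin{theorem}\label{thm:window}
For every $\varepsilon>0$ there is $c>0$ such that the following holds for large $k$. Let $\gamma=\gamma(k,\beta,\chi)$, where $\chi\in\BZ$ and $\beta\in\BZ H^2+\ell EH$ for an integer $0\leq\ell\leq k$. If
\[
-\frac1{24}+\varepsilon\leq\frac{\hat n(\gamma)}{\kappa k^3}\leq\frac1{18}-\varepsilon,
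\]
then $M(\gamma)$ has at least $\exp(ck^3)$ generically smooth irreducible components, and $\dim\HH(M(\gamma))\geq\exp(ck^3)$.
\end{theorem}

\begin{proof}
\emph{Step 1: matching the charges.} Choose $0<x_1<x_2<1/6$ with $\varphi(x_1)<-\frac1{24}+\frac\varepsilon2$ and $\varphi(x_2)>\frac1{18}-\frac\varepsilon2$. Set $\eta=x_1/2$ and choose $\delta>0$ with
\[
\kappa\delta^2\leq\eta/11,\qquad\delta^3<\varepsilon/4,\qquad\sqrt{6x_2}+5\delta<1,\qquad5\delta<1/7.
\]
We apply Proposition \ref{prop:main} with $u=a$.

Twisting by $\OO_X(i)$ does not change the isomorphism class of $M(\gamma)$. It replaces $\beta$ by $\beta-ikH^2$, and it keeps $\chi$ integral because $ik(i-k)$ is even. So we may let $m=H\cdot\beta/\kappa$ run through an arithmetic progression of step $k$. For each term in $[x_1k^2,x_2k^2]$, the equations \eqref{eq:charges} determine integers $t\in[\eta k^2,x_2k^2]$ and $j$. By \eqref{eq:nhat},
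\[
j=\kappa k^3\bigl(\varphi(m/k^2)-\delta^3\bigr)-\hat n(\gamma)+o(k^3).
\]
This is negative for the first term and positive for the last. By \eqref{eq:charges} and \eqref{eq:nhat}, consecutive values of $j$ differ by $O(k^2)$. We can therefore fix a twist with $0\leq j\leq k^2\log k$.

We obtain $\exp(ck^3)$ disjoint smooth open towers $Y\subset I_\chi(\beta)$. By \eqref{eq:subadd}, their curves satisfy
\[
\reg C^\flat\leq k/7,\qquad\reg C\leq\bigl(\sqrt{6x_2}+5\delta+o(1)\bigr)k\leq k.
\]
Hence $H^1(I_C(k))=H^2(I_C(k))=0$ and $H^0(I_C(k))\neq0$. The pairs $(C,D)$ with $C\in Y$ and $C\subset D\in|kH|$ form a projective bundle $\BP_Y\to Y$.

\emph{Step 2: stability.} We show that $F=I_{C/D}$ is stable for \emph{every} point of $\BP_Y$, with respect to the slope $\mu=H\cdot\ch_2/H^2\cdot\ch_1$. This implies Gieseker stability.

The sheaf $F\subset\OO_D$ is pure, and it equals $\OO_D$ at the generic points of $D$. So a nonzero proper pure two-dimensional quotient $F'$ is the image of $F$ in $\OO_{D'}$, for some divisor $0<D'<D$. Write $H^2\cdot D'=\kappa y$, so that $1/\kappa\leq y<k$. Let $\kappa m'$ be the total degree of the components of $C$ contained in $D'$. The Hodge index theorem gives $H\cdot D'^2\leq\kappa y^2$, and therefore
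\[
\mu(F')\geq-\frac y2-\frac{m'}{y},\qquad\mu(F)=-\frac k2-\frac mk.
\]
It is enough to prove that
\begin{equation}\label{eq:stable}
\frac{m'}{y}<\frac{k-y}{2}+\frac mk.
\end{equation}
If $y>2m/k$, this follows from $m'\leq m$ and $\frac my=\frac mk+\frac{(k-y)m}{ky}$.

Suppose $y\leq2m/k$. Then $y\leq k/3$, and the right side of \eqref{eq:stable} is at least $k/2$. The curve $C^\flat$ is cut out by forms of degree at most $k/7$, so by B\'ezout's theorem it contributes at most $k/7$ to $m'/y$. By Lemma \ref{lem:sections}, the $\Sigma_l$ contribute less than $(y+1)^2/y\leq k/3+2+\kappa$. Since $\frac13+\frac17<\frac12$, the inequality \eqref{eq:stable} holds for large $k$.

\emph{Step 3: deformations.} We now have a morphism $\BP_Y\to M(\gamma)$. Consider the sequence
\begin{equation}\label{eq:pair}
0\to\OO_X(-k)\to I_C\to F\to0.
\end{equation}
It gives $H^1(F(k))=0$ and $H^2(F(k))=\BC$. By Serre duality,
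\[
\Ext^1(F,\OO_X(-k))=\BC,\qquad\Ext^2(F,\OO_X(-k))=0.
\]
Thus $F$ determines the extension \eqref{eq:pair}, and hence the pair $(C,D)$. Applying $\Hom(F,-)$ gives $\Ext^1(F,F)\cong\Ext^1(F,I_C)$. Applying $\Hom(-,I_C)$ gives
\[
0\to\BC\to H^0(I_C(k))\to\Ext^1(F,I_C)\to\Ext^1(I_C,I_C)\to0.
\]
Since $H^1(\OO_X)=0$, the last term is the tangent space to $\Hilb X$ at $C$. So $\dim\Ext^1(F,F)=\dim\BP_Y$, and the disjoint union of the bundles $\BP_Y$ is an open subscheme of $M(\gamma)$. Lemma \ref{lem:survive} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:enigma}]
Take $H$ to be a multiple of $P$, and rescale so that $\gamma=(0,H,Q,s)$. By hard Lefschetz and $H^2(\OO_X)=0$, we have $-Q=E_0H$ for a $\BQ$-divisor $E_0$. Choose positive integers $i$ and $q$ such that $E=q(E_0+iH)$ is integral and very ample, with $E-H$ ample. If $k$ is divisible by $6q$ and by the denominator of $s$, then $k\gamma$ has the form required in Theorem \ref{thm:window}, with $\ell=k/q$. Finally, $\hat n(k\gamma)/k^3$ tends to $0$, which lies inside the window.
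\end{proof}

\subsection{Proof of Theorem \ref{thm:cardy}}\label{sec:cardy}

Let $(T,L)$ be a rigid pair such that $c_1(L)$ pushes forward to $\beta$. Let $Z\subset T$ be a subscheme of length
\[
l=n+\tfrac12(L^2-H\cdot\beta).
\]
The sheaf $F=I_{Z/T}\otimes L$ on $X$ is stable and has the required Chern character.

The divisor of a first order deformation $F'$ of $F$ is a first order deformation $T'$ of $T$. Its equation kills $F'$ away from $Z$, hence everywhere by purity. Then $F'$ is a perfect sheaf on $T'$, and its determinant extends $L$. By rigidity $T'$ is the trivial deformation, so $F'$ is a deformation on $T$. As $H^1(\OO_T)=0$, we get $\dim\Ext^1(F,F)=2l$. Thus $\Hilb^lT$ is a connected component of the moduli scheme.

By \eqref{eq:local}, this component contributes at least its topological Euler characteristic to $\dim\HH$. The surface $T$ has Euler characteristic $c_L$. By \cite{Goettsche}, that of $\Hilb^lT$ is the number of $c_L$-colored partitions of $l$, which is asymptotic to a positive multiple of
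\[
l^{-\frac{c_L+3}{4}}\exp\bigl(2\pi\sqrt{c_Ll/6}\bigr).
\]

The pushforward $H^2(T,\BZ)\to H^4(X,\BZ)$ is onto by the Lefschetz theorem. So the projections $\lambda\in V$ of the classes above $\beta$ form a translate of a lattice. At least a constant times $n^{v/4}$ of them lie in $\Omega$ and have norm at most $n^{1/4}$. They give distinct rigid pairs, with $l=n+O(\sqrt n)$. Summing their contributions, and using $v=c_L-2-b_2(X)$, gives the theorem.\qed

\section{Proof of Proposition \ref{prop:main}}\label{sec:construction}

We build nodal curves in layers. The Calabi--Yau condition prevents the nodes from being smoothed. Each component is determined, up to finite ambiguity, by the points where it meets the previous layer, and this makes the families towers. The entropy comes from the choice of dual graph.

\subsection{Nodal configurations}

\begin{definition}
A \emph{configuration} is a connected nodal curve $C\subset X$ with an ordering $C_1,C_2,\dots$ of its components, subject to two conditions.
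\begin{enumerate}
\item Each $C_\alpha$ is smooth of genus at least $2$ and is a smooth point of $\Hilb X$. Two components meet in at most one point.
\item For each $\alpha$, the map $H^0(N_{C_\alpha})\to\bigoplus_pT_pX/T_pC$ is onto, where $p$ runs over the nodes at which $C_\alpha$ meets earlier components.
\end{enumerate}
The component $C_\alpha$ is \emph{pinned} if no nonzero section of $N_{C_\alpha}$ vanishes at all of these nodes.
\end{definition}

\begin{lemma}\label{lem:smooth}
A configuration is a smooth point of $\Hilb X$. Its small deformations are the deformations of the components that preserve all the nodes.
\end{lemma}

\begin{proof}
In the product of the germs of $\Hilb X$ at the $C_\alpha$, the persistence of a node $p$ is one equation. Its differential is the difference of the two normal vectors in the line $T_pX/T_pC$. By condition (2) these differentials are independent. So the equations define a smooth germ $\mathcal W$, which maps injectively to $\Hilb X$. It remains to see that $h^0(N_C)\leq\dim\mathcal W$.

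We use the usual description of the normal bundle of a nodal curve \cite{HHsmoothing}. Near a node $p$, write $C=\{xy=z=0\}$ and $C_\alpha=\{y=z=0\}$. A section $\xi$ of $N_C$ restricts to a meromorphic section
\[
\bigl(c_p/x+O(1)\bigr)\partial_y+O(1)\partial_z
\]
of $N_{C_\alpha}$, where $c_p=\xi(xy)(p)$. For $\zeta\in H^0(N_{C_\alpha})$, the product $\xi\wedge\zeta$ is a meromorphic section of $\det N_{C_\alpha}\cong\omega_{C_\alpha}$. Its residue at $p$ is a fixed nonzero multiple of $c_p$ times the image of $\zeta$ in $T_pX/T_pC$.

The residue theorem and condition (2) give $c_p=0$ at all nodes of the last component. By descending induction on $\alpha$, all the $c_p$ vanish. So $\xi$ restricts to regular sections of the $N_{C_\alpha}$, whose $\partial_z$-coefficients agree at the nodes. This is a tangent vector to $\mathcal W$.
\end{proof}

We call components $\Sigma_1,\dots,\Sigma_t$ of a configuration \emph{free} if they are linear sections and the map $\mathcal W\to\Gr^t$ is a submersion. Free components can be made general by a small deformation of the configuration.

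\subsection{The seed}

\begin{lemma}\label{lem:seed}
For every $t_0$ there is a configuration $B$, with components $B_i\in|L_i|$ and $B'_j\in|L'_j|$ on rigid pairs $(T_i,L_i)$ and $(T'_j,L'_j)$, such that the following hold.
\begin{enumerate}
\item The bundles $L_i(-1)$ and $L'_j(-1)$ are ample, and each component deforms only within its linear system.
\item The curves $T_i\cap T'_j$ are smooth, and the nodes of $B$ are points $p_{ij}\in B_i\cap B'_j$, one for each pair $(i,j)$.
\item No nonzero normal section of a component vanishes at all of its nodes.
\item One can add $t_0$ pinned free components to $B$, which meet pairwise disjoint sets of $\nu$ curves $B_i$ and no other component.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{The surfaces.} In the notation of \S\,\ref{sec:rigid}, choose small closed balls $\Omega_1,\Omega_2\subset\Omega$ such that every member of $\tau(\Omega_1)$ is transverse to every member of $\tau(\Omega_2)$. Let $R$ be large. The dilated ball $R\Omega_i$ contains on the order of $R^v$ integral classes $\lambda$, on which $\lambda^2$ takes $O(R^2)$ values. In each ball, keep only the classes with the most frequent value. At least a constant times $R^{v-2}$ remain.

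Since $\tau$ is a submersion, the preimage of a line of $|H|$ contains $O(R^{v-2(h-2)})$ of these classes, uniformly in the line. So $O(R^4)$ lines account for $O(R^{v-2h+8})=o(R^{v-2})$ classes. Choosing one class at a time, we can select any prescribed number $O(R^2)$ of classes from each ball, so that the corresponding surfaces are distinct and no three lie in a pencil.

By compactness there is $c_0>0$ such that $\lambda+c_0RH$ is a K\"ahler class on $\tau(\lambda)$ for all $\lambda\in R\Omega_i$. Let $L$ be a line bundle of class $\lambda+\lceil3c_0R\rceil H$. For large $R$, Kodaira vanishing and Castelnuovo--Mumford regularity show that $H^1(L)=H^2(L)=0$ and that $L(-\nu-1)$ is globally generated. In particular:
\begin{equation}\label{eq:bpf}
\text{the members of $|L|$ through at most $\nu$ given points have no other base point.}
\end{equation}
By Riemann--Roch, $\dim|L|$ takes a single value $e_i$ on the $i$th ball, and $e_i$ is of order $R^2$. Select $e_2$ pairs $(T_i,L_i)$ from the first ball and $e_1$ pairs $(T'_j,L'_j)$ from the second. We may assume $e_2\geq\nu t_0$.

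Let $(T,L)$ be one of these pairs and $A\in|L|$ a smooth curve. The restriction $H^0(\OO_T(1))\to H^0(\OO_A(1))$ is bijective, by Serre duality and $H^1(L)=H^2(L)=0$. So a first order deformation of $A$ in $X$ is a divisor on a first order deformation of $T$, which must be trivial by rigidity. Hence $H^0(N_A)=H^0(L)/\BC$. This gives (1).

\emph{The curves.} On $T_i$ we have $e_1$ distinct irreducible curves $\Gamma_{ij}=T_i\cap T'_j$. The restriction of $H^0(L_i)$ to the union of any $r\geq1$ of them has rank
\[
h^0(L_i)-h^0(L_i(-r))\geq\min(2r,e_1+1)\geq r+1.
\]
Apply Rado's theorem to the evaluation functionals, listing any one of the curves twice. It shows that general points $p_{ij}\in\Gamma_{ij}$ lie on a unique $B_i\in|L_i|$, and that $B_i$ contains no $\Gamma_{ij}$. Thus $\prod_j\Gamma_{ij}\dashrightarrow|L_i|$ is generically finite, and so it is dominant. Define $B'_j\in|L'_j|$ in the same way from the same points.

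Each of these curves is general in its linear system. If some of its defining points are fixed, it is general among the members through them. The curves $B_i$ depend on disjoint sets of parameters, so they are disjoint. The same holds for the $B'_j$. The curves $B_i$ and $B'_j$ share only the parameter $p_{ij}$, so by \eqref{eq:bpf} they meet only there. Each is transverse to the surface containing the other. Since the $p_{ij}$ impose independent conditions, $B$ is a configuration, with the $B_i$ listed first, and (2) and (3) hold.

\emph{The free components.} Fix a set $\sigma$ of $\nu$ indices $i$. A general linear section spans a $\BP^{\nu-1}$, and its intersections with the $T_i$ span distinct hyperplanes of that space. By Rado's theorem it passes through independent points $x_i\in T_i$, $i\in\sigma$. Hence $\prod_{i\in\sigma}T_i\dashrightarrow\Gr$ is dominant.

Choose general points $x_i\in B_i$. They are jointly general in $\prod_iT_i$, so the linear section $\Sigma$ through them is general. Given the $x_i$, the curve $B_i$ with $i\in\sigma$ is general among the members through $x_i$. The other $B_i$ are independent of $\Sigma$. Each $B'_j$ shares with $\Sigma$ only the $\nu$ parameters $p_{ij}$ with $i\in\sigma$. By \eqref{eq:bpf}, $\Sigma$ meets $B$ only at the $x_i$, where it is transverse to $T_i$. The evaluation map $H^0(N_\Sigma)\to\bigoplus_iN_\Sigma|_{x_i}$ is bijective, so $B\cup\Sigma$ is a configuration in which $\Sigma$ is pinned. Doing this for $t_0$ disjoint sets $\sigma$ gives jointly general linear sections, which proves (4).
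\end{proof}

We fix $t_0$ large enough for the numerical inequalities in the proof of Lemma \ref{lem:amplify}, which involve only $X$ and $H$. We then fix a seed $B$.

\begin{definition}
A configuration is \emph{admissible} if its components are divided, in order, into layers $0,1,2,\dots$ as follows. Layer $0$ is a deformation of $B$ satisfying Lemma \ref{lem:seed}\,(3). For $i\geq1$, each component of layer $i$ is pinned and meets only components of layers $i\pm1$. Its set of neighbours in layer $i-1$ is nonempty and distinguishes it from the other components of layer $i$.
\end{definition}

\begin{lemma}\label{lem:tower}
The irreducible component $Y$ of $\Hilb X$ through an admissible configuration $C$ is a tower. It determines the dual graph of $C$, with the vertices of layer $0$ labelled.
\end{lemma}

\begin{proof}
Let $K=\BC(Y)$. By Lemma \ref{lem:smooth}, the geometric generic curve has the same dual graph as $C$. A seed curve is the only component on its surface, since by Lemma \ref{lem:seed}\,(1) any other would meet it with intersection number at least $2$. This proves the second claim, and shows that the Galois group of $K$ fixes the seed vertices. The layer of a vertex is its distance from the seed. By induction on the layers, the Galois group fixes every vertex. So all components and all nodes are defined over $K$.

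We now build $K$ from $\BC$. First adjoin the nodes of the seed, one at a time. They are points of the fixed curves $T_i\cap T'_j$, which have genus $\kappa+1\geq2$. By Lemma \ref{lem:seed}\,(3), adjoining the Hilbert points of the seed curves is then a finite extension. For each later component, adjoin its nodes with earlier components, which are points of curves of genus at least $2$ over the current field. Then adjoin its Hilbert point, which is a finite extension because the component is pinned.

Adjoining a point of a curve gives either a finite extension or the function field of that curve. The process ends with $K$, so $K$ is a tower.
\end{proof}

\subsection{Attaching complete intersections}

\begin{lemma}\label{lem:attach}
Let $C$ be a configuration with free components $\Sigma_1,\dots,\Sigma_t$. Fix a type $(D_1,D_2)$ and a subset $\sigma\subset\{1,\dots,t\}$ with
\[
\max(d_1,d_2)\leq|\sigma|\leq d_1+d_2-3.
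\]
After a small deformation of $C$, there is a smooth family $\mathcal A$ of curves of this type whose general member $A$ has the following properties.
\begin{enumerate}
\item It meets $C$ exactly in one point of each $\Sigma_l$, $l\in\sigma$. The union $C\cup A$ is a configuration in which $A$ is pinned and $\Sigma_1,\dots,\Sigma_t$ are free.
\item It avoids any prescribed curve that contains none of the $\Sigma_l$.
\item The tangent space $W\subset H^0(N_A)$ to $\mathcal A$ is the common kernel of $|\sigma|$ general rank one quotients of general fibres of $N_A$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the irreducible variety of tuples $(A,(x_l,\Sigma_l)_{l\in\sigma})$, where $A$ has the given type, $\Sigma_l$ is a linear section, and $x_l\in A\cap\Sigma_l$. The rank one quotients of the fibres of $N_A$ form a ruled surface, embedded as a nondegenerate surface in $\BP^{d_1+d_2-1}$. For a general tuple, the quotients $N_A|_{x_l}/T_{x_l}\Sigma_l$ are general points of this surface.

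In particular they are independent functionals on $H^0(N_A)$. They are the differentials of the incidence conditions, so the variety of tuples dominates $\Gr^{|\sigma|}$. By freeness, we can deform $C$ so that its components $(\Sigma_l)_{l\in\sigma}$ come from a general tuple. Let $\mathcal A$ be a neighbourhood of this tuple in its fibre. Then (3) holds.

By the trisecant lemma, the span of these points meets the ruled surface nowhere else. This says that $W\to N_A|_x$ is onto for $x\notin\{x_l\}$ and has rank one at each $x_l$. So $x_l$ moves along $\Sigma_l$ as $A$ varies. Away from the marked points, the universal curve over $\mathcal A$ maps submersively to $X$. The preimage of a curve there has codimension two, and cannot dominate $\mathcal A$. This proves (2) and the first assertion of (1).

Independence of the functionals shows that $C\cup A$ is a configuration. It also shows that every first order deformation of $C$ lifts to $C\cup A$, so the $\Sigma_l$ remain free. Finally, $A$ is pinned because the $x_l$ are at least $\max(d_1,d_2)$ general points of $A$.
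\end{proof}

The conditions obtained in this way are open. They persist under the small deformations made when the lemma is applied again.

\subsection{Producing many free components}

\begin{lemma}\label{lem:amplify}
For every $t\geq1$ there is an admissible configuration $R_t\cup\Sigma_1\cup\dots\cup\Sigma_t$ whose last layer consists of $t$ free components, such that
\[
[R_t]\in\BZ H^2,\qquad\deg R_t=O(t^{10/11}),\qquad\reg R_t=O(t^{5/11}),\qquad\chi(\OO_{R_t})=O(t).
\]
\end{lemma}

\begin{proof}
For $t\leq t_0$ use Lemma \ref{lem:seed}. For $t>t_0$, start with the configuration $C'$ for $t'=\lceil t^{10/11}\rceil<t$, with its free components made general. Let $b$ be maximal with $N:=N_b<t'$, and set $q=\lceil5t^{1/11}\rceil$. Since $t_0$ is large and $\nu\geq11$,
\[
N\geq t'/2,\qquad\binom{t'}{N}\geq\nu q,\qquad q^\nu\geq t,\qquad\lceil t/q\rceil\leq N/2.
\]
By Lemma \ref{lem:attach}, attach a layer of $\nu q$ curves of type $(bH,bH)$ along distinct $N$-element subsets of the free components. Call the result $R_t$.

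Let $G$ be one of the new curves, and let $y_1,\dots,y_r$ be $r\leq N/2$ general points on it. The map $H^0(N_G)\to\bigoplus_iN_G|_{y_i}$ is onto, with kernel of dimension $2N-2r\geq N$. The $N$ general functionals of Lemma \ref{lem:attach}\,(3) are independent on this kernel. So $W$ still surjects onto $\bigoplus_iN_G|_{y_i}$. Consequently, if we mark at most $N/2$ points on each new curve, and vary the curves and the points with $C'$ fixed, then all the marked points are jointly general in $X$.

Divide the new curves into $\nu$ groups indexed by $\BZ/q$. An element of $(\BZ/q)^\nu$ selects one curve from each group. By filling cosets of the diagonal one after another, choose $t$ distinct elements so that each curve is selected at most $\lceil t/q\rceil$ times. For each element, mark a new general point on each of the $\nu$ selected curves. Let $\Sigma_l$ be the linear section through these points.

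The $\Sigma_l$ are jointly general, even with $C'$ fixed. So they are disjoint from each other and from $C'$. Each $\Sigma_l$ is also general with respect to any curve $G$ that it does not select, and so avoids it. If $G$ is selected, with marked point $y$, then for fixed $(G,y)$ the curve $\Sigma_l$ is a general linear section through $y$. It therefore meets $G$ only at $y$, in a node. As in Lemma \ref{lem:seed}, evaluation of $H^0(N_{\Sigma_l})$ at the $\nu$ nodes is bijective. So the configuration is admissible and the $\Sigma_l$ are free.

Finally, $b=O(t^{10/33})$ and $q=O(t^{1/11})$. In passing from $R_{t'}$ to $R_t$, the degree changes by $O(t'+qb^2)=O(t^{10/11})$ and the Euler characteristic by $O(t'+qb^3)=O(t)$. By \eqref{eq:subadd} and Lemma \ref{lem:sections}, the regularity increases by at most $O(\sqrt{t'}+qb)=O(t^{5/11})$. Summing over the recursion gives the estimates. Every component has class in $\BZ H^2$.
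\end{proof}

\subsection{The last layer}

\begin{proof}[Proof of Proposition \ref{prop:main}]
Take the configuration of Lemma \ref{lem:amplify} with $k^2$ free components. Delete all but $t$ of them, and make these general. By Lemma \ref{lem:attach} we attach a last layer, along pairwise distinct subsets of $\{1,\dots,t\}$. It consists of three kinds of curves.
\begin{itemize}
\item[(a)] Write $\ell=\sum b_i^2$ with at most four nonzero terms. Attach one curve of each type $(b_iH,b_iE)$, with $\max(d_1,d_2)=O(k^{3/2})$ nodes.
\item[(b)] Set $b=\lfloor k^{3/5}\rfloor$ and $w=\lfloor k^{3/10}\rfloor$. Attach $w$ curves of type $(bH,bH)$, with $wN_b+j$ nodes in total. This is possible because each may have between $N_b$ and $2N_b-3$ nodes, while $N_b=o(k^2)$ and $wN_b$ is of order $k^{21/10}$.
\item[(c)] Attach $u$ curves $A_1,\dots,A_u$ of type $(H,aH)$, each with $f_a$ nodes.
\end{itemize}
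The result is an admissible configuration $C$.

\emph{The charges.} The number $\chi(\OO_C)$ is the sum of the Euler characteristics of the components, minus the number of nodes. Counting each component together with its nodes on earlier ones, $\Sigma_l$ contributes $-\kappa-\nu$ and $A_i$ contributes $-\theta$, where
\[
\theta=\tfrac12\kappa a(a+1)+f_a=\kappa a^2+O(k).
\]
So \eqref{eq:charges} holds. The integers $m_*=O(k^{20/11})$ and $\chi_*=O(k^{21/10})$ collect the remaining contributions of $R_{k^2}$, (a) and (b). They do not depend on $t$, $u$ or $j$.

\emph{The regularity.} Let $C^\flat$ be the union of the components other than $\Sigma_1,\dots,\Sigma_t$. By \eqref{eq:subadd}, the union of $R_{k^2}$ with the curves (a) and (b) has regularity $O(k^{10/11})$. It remains to treat the $A_i$.

Let $S_i\in|H|$ be the surface containing $A_i$. In Lemma \ref{lem:attach}\,(3), the projection $W\to H^0(\OO_{A_i}(1))$ is injective, because a section of $\OO_{A_i}(a)$ vanishing at $f_a$ general points is zero. By dimension it is bijective. So $S_i$ is general in $|H|$ when $A_i$ is attached, and avoids any prescribed finite set. Together with Lemma \ref{lem:attach}\,(2), this lets us arrange inductively that no point of any $A_i$ lies on two of the other surfaces.

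Let $s_i$ and $g_i$ be equations for $A_i$, of degrees $1$ and $a$. For fixed $i$, the forms
\[
\prod_{r\neq i}s_r\qquad\text{and}\qquad g_l\prod_{r\neq i,l}s_r\quad(l\neq i)
\]
vanish on all the other curves (c) and have no common zero on $A_i$. The ideal they generate therefore contains two forms of degree $\rho=u+a$ with no common zero on $A_i$. These give an exact sequence
\[
0\to\OO_{A_i}(n-2\rho)\to\OO_{A_i}(n-\rho)^{\oplus2}\to\OO_{A_i}(n)\to0.
\]
For $n\geq2\rho+a+2$, the first term has no $H^1$. By the Koszul complex, sections of $\OO_{A_i}(n-\rho)$ extend to $X$. So every section of $\OO_{A_i}(n)$ extends to a section of $\OO_X(n)$ vanishing on the other curves (c). Also $H^1(\OO_{A_i}(n))=0$. It follows that $\reg(\bigcup_iA_i)\leq2u+3a+O(1)$, and \eqref{eq:subadd} gives the bound for $C^\flat$.

\emph{The count.} Fix the subsets used in (a) and (b), and let the collection of $u$ subsets used in (c) vary. The earlier layers have no nontrivial automorphism fixing the seed. So different collections give nonisomorphic labelled graphs, and by Lemma \ref{lem:tower} they give different components of $I_\chi(\beta)$. Each component is a tower, and is generically smooth by Lemma \ref{lem:smooth}.

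The hypothesis $\kappa\delta^2\leq\eta/11$ gives $t/f_a\geq22-o(1)>e^3$, so $\binom{t}{f_a}\geq e^{3f_a}$. The number of collections is therefore at least
\[
\binom{\binom{t}{f_a}-w-4}{u}\geq\exp\bigl(3uf_a-O(k\log k)\bigr)\geq\exp\bigl(\tfrac32\kappa ua^2-O(k^2)\bigr).
\]
The required properties of $C^\flat$ and of the $\Sigma_l$ hold on a dense open subset of each component. Shrinking these subsets to be smooth and disjoint completes the proof.
\end{proof}

\end{document}
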